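\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hn}{\mathbb{H}_n}
\newcommand{\Ch}{\mathbb{S}}
\newcommand{\OP}{\mathcal{O}_{\mathbf{P}}}
\newcommand{\oP}{o_{\mathbf{P}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\argmax}{argmax}
\DeclareMathOperator*{\argmin}{argmin}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

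\title[The NPMLE in deconvolution]{The Groeneboom--Wellner deconvolution
conjecture: limit theory via localized envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1992 Groeneboom and Wellner conjectured a pointwise limit law for the
nonparametric maximum likelihood estimator (NPMLE) of a distribution
function observed through additive noise with a decreasing density. The
conjectured rate is $n^{1/3}$, and the conjectured limit is an explicit
multiple of Chernoff's distribution.

We find the limit law for signals supported on a compact interval, under
regularity and tail conditions on the noise. The conjecture holds for all
such signals if and only if the noise density has no jump other than the
one at the origin. Further jumps couple the values of the NPMLE at distant
points, and the limit is a vector-valued isotonic regression of correlated
white noise. In particular the conjecture is false for uniform noise, for
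which we obtain the correct limit.

The proof uses the localized envelopes of the monotone model on a sequence
of shrinking windows. It needs no explicit representation of the estimator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $Z_1,\ldots,Z_n$ be i.i.d.\ observations from the deconvolution model
\begin{align}\label{model}
Z_i=X_i+Y_i,\qquad 1\le i\le n.
\end{align}
The signal $X_i\ge0$ has an unknown distribution function $F_0$. The noise
$Y_i$ is independent of $X_i$ and has a known density $g$, the
\emph{kernel}, which vanishes on $(-\infty,0)$ and is non-increasing on
$[0,\infty)$. With $h_F(z)\equiv\int g(z-x)\,dF(x)$, the
\emph{nonparametric maximum likelihood estimator} (NPMLE) is
\begin{align}\label{npmle}
\hat F_n\in\argmax_F\sum_{i=1}^n\log h_F(Z_i),
\end{align}
where $F$ ranges over all distribution functions on $[0,\infty)$.

Suppose that $g$ jumps at $0=a_0<a_1<\dots<a_m$, and put
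$b_i\equiv g(a_i)-g(a_i-)$ and $h_0\equiv h_{F_0}$. Let
$\Ch\equiv\argmin_x\{W(x)+x^2\}$, where $W$ is a standard two-sided
Brownian motion, so that $\Ch$ has Chernoff's distribution. Groeneboom and
Wellner \cite[Part II, Chapter 5]{GW92} conjectured that for piecewise
smooth $g$, and at any $t$ near which $F_0$ has a positive continuous
derivative $f_0$,
\begin{align}\label{conj}
n^{1/3}\big(\hat F_n(t)-F_0(t)\big)\rightsquigarrow
\Big(\frac{4f_0(t)}{I(t)}\Big)^{1/3}\Ch,\qquad
I(t)\equiv\sum_{i=0}^m\frac{b_i^2}{h_0(t+a_i)}.
\end{align}
They derived this limit for one step of the iterative convex minorant
algorithm started at $F_0$, and their working hypothesis was that the NPMLE
behaves in the same way. See also \cite{GJ14}. The conjecture is known in
two cases where the NPMLE is an explicit isotonic regression
\cite{GW92,vEvZ96,J98}.

\begin{theoremA}
The convergence \eqref{conj} holds if $g$ is exponential, or if $g$ is
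uniform on $[0,1]$ and $F_0(1)=1$.
\end{theoremA}

For other kernels the NPMLE is defined only implicitly. Global rates follow
from entropy bounds \cite{vdG00}. Pointwise limits are known for a
different, explicit estimator \cite{vEJvZ98}, and for the NPMLE in a
related model where uniform noise has an observed, continuously
distributed scale \cite{G24}. To our knowledge the original question has
remained open.

\begin{question}\label{q1}
For which kernels does \eqref{conj} hold?
\end{question}

Even uniform noise is not understood when $F_0(1)<1$. Groeneboom and
Jongbloed \cite{GJ25} recently returned to this case and compared two
competing conjectures by simulation.

\begin{question}\label{q2}
What is the limit law of the NPMLE in uniform deconvolution when
$F_0(1)<1$?
\end{question}

Our first contribution is a limit theorem for the NPMLE when $F_0$ is
supported on a compact interval (Theorem \ref{thm:main}). If $g$ is
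continuous on $(0,\infty)$, the limit is the conjectured one. If $g$ has
further jumps, the values of $\hat F_n$ near $t$ interact with its values
near the points $t+a_i-a_j$. This interaction is described by a positive
definite matrix $Q$ with $Q_{11}=I(t)$, and the limit is a vector-valued
isotonic regression in the metric $Q$. This answers Question \ref{q2}.

Our second contribution is to show that the interaction changes the law
(Theorem \ref{thm:regimes}). For \emph{every} kernel in our class with a
jump in $(0,\infty)$, there is an $F_0$ with a smooth positive density for
which \eqref{conj} fails (Theorem \ref{thm:dichotomy}). This disproves the
conjecture as originally stated and answers Question \ref{q1} within our
class.

One step of the proof uses a notion from Han and Wellner \cite{HW18}, who
studied least squares regression with heavy-tailed errors. They observed
that an $L_2$ ball in a shape-constrained model has a small pointwise
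envelope, and that this \emph{localized envelope}, used interval by
interval, can replace an explicit formula for the estimator. We use such
envelopes on shrinking windows around $t$. An $L_2$ bound on one window
gives an envelope there. The envelope lets us perturb $\hat F_n$ towards
$F_0$ inside the window at a small cost, and optimality of $\hat F_n$ then
gives an $L_2$ bound on a smaller window. Iteration leads from the global
rate down to windows of length $n^{-1/3}$.

\subsection{Notation}
We write $\hat h_n\equiv h_{\hat F_n}$ and $\Delta_n\equiv\hat F_n-F_0$.
The law of $Z_1$ is $H_0$, and $\Hn$ is the empirical measure of the
sample. For functions, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ refer
to Lebesgue measure, $\TV$ is total variation, and
$w_y\equiv w(\cdot-y)$. For a random variable,
$\|\xi\|_p\equiv(\E|\xi|^p)^{1/p}$. Functions of locally bounded variation
are taken right-continuous. The \emph{clip} to $[\alpha,\beta]$ is the map
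$\phi(y)\equiv(y\vee\alpha)\wedge\beta$; both $\phi$ and
$y\mapsto y-\phi(y)$ are non-decreasing. We abbreviate `greatest convex
minorant' to GCM and `with probability tending to one' to w.h.p. Constants
$c,C$, and those implicit in $\lesssim$, may depend on $g$, $F_0$ and $t$
but not on $n$.

\subsection{Organization}
Section \ref{sec:limit} states the limit theorem. Section \ref{sec:jumps}
studies kernels with several jumps. The main proofs are in Section
\ref{sec:proofs}, and three global estimates that they use are proved in
Section \ref{sec:technical}.

\section{Limit distribution of the NPMLE}\label{sec:limit}

\subsection{The general limit theorem}
A maximizer in \eqref{npmle} exists, because moving mass to the nearest
observation on its right does not decrease the likelihood. It need not be
unique, and our results hold for any measurable choice. Put
$a\equiv\sup\{y:g(y)>0\}$. We assume the following about the kernel.
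\begin{enumerate}
\item[(G)] As measures on $\R$,
$dg=\sum_{i=0}^mb_i\delta_{a_i}+g'(y)\,dy$, where $b_i\ne0$ and $g'$ is
bounded and vanishes outside $[0,a]$. If $a=\infty$, then in addition
$\E Y_1^4<\infty$, $|g'(y)|\le Cg(y-1)$ for $y\ge1$, and
\begin{align}\label{tail}
\int_L^\infty\frac{g(y-L)^{3/2}}{g(y)}\,dy<\infty\quad
\text{for every }L>0.
\end{align}
\end{enumerate}

\begin{definition}
Let $F_0$ have support $[0,M]$. The \emph{cluster} of $t\in(0,M)$ is the
smallest set $\mathcal T\subset[0,M]$ that contains $t$ and has the
following property: if $x\in\mathcal T$ and $x+a_i-a_j\in[0,M]$, then
$x+a_i-a_j\in\mathcal T$.
\end{definition}

\begin{enumerate}
\item[(F)] The support of $F_0$ is $[0,M]$ with $0<M<\infty$. The cluster
$\mathcal T=\{t_1,\ldots,t_r\}$ of $t=t_1$ is a finite subset of $(0,M)$,
and $F_0$ has a positive continuous derivative $f_0$ near each $t_j$.
\end{enumerate}

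Let $\mathcal Z\equiv\{t_j+a_i:1\le j\le r,\ 0\le i\le m\}$. For
$z\in\mathcal Z$, let $\beta_z\in\R^r$ be the vector whose $j$-th entry is
the jump of $g$ at $z-t_j$ (zero if there is none). Define
\begin{align}\label{defQ}
Q\equiv\sum_{z\in\mathcal Z}\frac{\beta_z\beta_z^\top}{h_0(z)},\qquad
f=(f_1,\ldots,f_r)^\top\equiv(f_0(t_1),\ldots,f_0(t_r))^\top.
\end{align}
When the $t_j$ are listed in increasing order, the vectors $\beta_{t_j}$
form a triangular matrix with diagonal $g(0)$. Hence $Q$ is positive
definite. Note that $Q_{11}=I(t)$.

\begin{definition}\label{def:iso}
Let $B:\R\to\R^r$ be continuous. A function $G:\R\to\R^r$ with
non-decreasing coordinates is a \emph{$(Q,f)$-isotonic regression} of $B$
if $G(x)=xf+o(|x|)$ as $|x|\to\infty$, and
\begin{align}\label{VI}
\int v(x)^\top\big\{dB(x)-Q\big(G(x)-xf\big)\,dx\big\}\le0
\end{align}
for every compactly supported $v$ such that $G+v$ has non-decreasing
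coordinates. Here $\int v^\top dB\equiv-\int B^\top dv$.
\end{definition}

Let $G_n$ be the process with coordinates
\[
G_{n,j}(x)\equiv n^{1/3}\big(\hat F_n(t_j+n^{-1/3}x)-F_0(t_j)\big),
\qquad1\le j\le r.
\]

\begin{theorem}\label{thm:main}
Assume (G) and (F). Let $B$ be a two-sided Brownian motion in $\R^r$ with
covariance matrix $Q$.
\begin{enumerate}
\item Almost surely $B$ has a unique $(Q,f)$-isotonic regression $G$. The
process $x\mapsto G(x)-xf$ is stationary and has moments of all orders.
\item The finite-dimensional distributions of $G_n$ converge to those of
$G$. In particular,
$n^{1/3}\big(\hat F_n(t)-F_0(t)\big)\rightsquigarrow G_1(0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:chernoff}
Assume (G) and (F). If $\mathcal T=\{t\}$, then \eqref{conj} holds. This
is the case whenever $g$ is continuous on $(0,\infty)$.
\end{corollary}

\begin{remark}
We comment on the scope of the assumptions.
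\begin{enumerate}
\item Away from the cluster no smoothness of $F_0$ is needed, and atoms
are allowed. The original conjecture puts no condition on the support of
$F_0$. We do not treat supports that are unbounded or have gaps.
\item If all $a_i$ are integer multiples of one number, and in particular
if $m\le1$, then every cluster is finite and only finitely many $t$ have a
cluster that meets $\{0,M\}$. Incommensurable jumps can produce infinite
clusters, which Theorem \ref{thm:main} does not cover.
\end{enumerate}
\end{remark}

\begin{remark}
Isotonic regression of finitely many vectors in a non-diagonal metric goes
back to \cite{SIK83}. The closest relative of $G$ that we know is the
system of coupled convex minorants found by Groeneboom, Maathuis and
Wellner \cite{GMW08} for current status data with competing risks. There
the coupling is between several functions at one location, and the matrix
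has a special form. Our uniqueness proof uses only positive definiteness.
\end{remark}

\subsection{Examples}

\begin{example}[Kernels with a single jump]
Corollary \ref{cor:chernoff} covers the triangular kernel $2(1-y)_+$, the
half-normal kernel, finite mixtures of exponentials, and kernels
proportional to $\exp(-y^\gamma)$ with $\gamma\ge1$ or to
$(1+y)^{-\gamma}$ with $\gamma>5$. In each case the limit is
$\big(4f_0(t)h_0(t)/g(0)^2\big)^{1/3}\Ch$.
\end{example}

\begin{example}[Short support]
If $M<\min_i(a_i-a_{i-1})$, then $\mathcal T=\{t\}$ and \eqref{conj}
holds, with every jump contributing to $I(t)$.
\end{example}

\begin{example}[Uniform kernel]\label{ex:uniform}
Let $g=\one_{[0,1)}$, and suppose that neither $t$ nor $M-t$ is an
integer. The cluster is $(t+\mathbb Z)\cap(0,M)$. Indexing coordinates by
the points of the cluster,
\[
v^\top Qv=\sum_{z\in(t+\mathbb Z)\cap(0,M+1)}
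\frac{(v_z-v_{z-1})^2}{F_0(z)-F_0(z-1)},
\]
where $v_z\equiv0$ for $z\notin(0,M)$. Theorem \ref{thm:main} with this
tridiagonal matrix is the answer to Question \ref{q2}.
\end{example}

\subsection{Proof strategy of Theorem \ref{thm:main}}
There are three steps.
\begin{enumerate}
\item[\textbf{(Step 1)}] The optimality conditions of the NPMLE contain
integrals of $\Delta_n$ over long intervals. In related censoring problems
such terms are handled by solving integral equations \cite{G96,G24}. We
show instead, by compactness, that $n^{1/3}\Delta_n$ tends to zero weakly
in $L_2$. Only the terms coming from the jumps of $g$ then remain.
\item[\textbf{(Step 2)}] We iterate between $L_2$ bounds and localized
envelopes to prove that $G_n$ is tight. The form of the iteration is
borrowed from regularity theory for variational problems \cite{Gi83}.
\item[\textbf{(Step 3)}] Every limit point satisfies Definition
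\ref{def:iso}. Uniqueness follows from the hole-filling argument of Widman
\cite{Wi71}.
\end{enumerate}

\section{Kernels with several jumps}\label{sec:jumps}

\subsection{Two extreme regimes}
The right side of \eqref{conj} does not involve the slope of $F_0$ at the
other points of the cluster. The true limit does.

\begin{theorem}\label{thm:regimes}
Consider a sequence of models satisfying (G) and (F) with $r=2$, whose
matrices $Q$ converge to a positive definite matrix. Let $G$ denote the
corresponding limit processes in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $f_2/f_1\to0$, then
$(4f_1/Q_{11})^{-1/3}\,G_1(0)\rightsquigarrow\Ch$.
\item If $f_2/f_1\to\infty$, then
$\big(4f_1(Q^{-1})_{11}\big)^{-1/3}\,G_1(0)\rightsquigarrow\Ch$.
\end{enumerate}
\end{theorem}

When $F_0$ is nearly flat at $t_2$, monotonicity pins down $\hat F_n$
there, and the NPMLE behaves at $t_1$ as if $F_0$ were known near $t_2$.
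When $F_0$ is steep at $t_2$, its values there act as a free nuisance
parameter. The two scales differ whenever $Q_{12}\ne0$, since
$(Q^{-1})_{11}=(Q_{11}-Q_{12}^2/Q_{22})^{-1}$.

\subsection{Resolution of the conjecture}

\begin{theorem}\label{thm:dichotomy}
Let $g$ satisfy (G). Then \eqref{conj} holds for all $(F_0,t)$ satisfying
(F) if and only if $g$ is continuous on $(0,\infty)$. If $g$ has a jump in
$(0,\infty)$, then \eqref{conj} fails for some $F_0$ with a $C^\infty$,
strictly positive density on $[0,M]$.
\end{theorem}

\begin{example}[Uniform kernel, continued]
Let $1<M<2$ and $0<t<M-1$, so that $\mathcal T=\{t,t+1\}$. Put
$p_0\equiv F_0(t)$, $p_1\equiv F_0(t+1)-F_0(t)$ and
$p_2\equiv1-F_0(t+1)$. Then
\[
Q=\begin{pmatrix}p_0^{-1}+p_1^{-1}&-p_1^{-1}\\
-p_1^{-1}&p_1^{-1}+p_2^{-1}\end{pmatrix},\qquad
(Q^{-1})_{11}=p_0(1-p_0).
\]
Two formulas naturally extend the known case $M\le1$: the limit in
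\eqref{conj}, and the current status limit
$\big(4f_0(t)F_0(t)(1-F_0(t))\big)^{1/3}\Ch$. Keep $p_0,p_1,p_2$ fixed. By
Theorem \ref{thm:regimes}, the first formula is approached as
$f_0(t+1)/f_0(t)\to0$ and is wrong when this ratio is large. The second is
approached as the ratio tends to infinity and is wrong when it is small.
\end{example}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preliminaries}
We use the following maximal inequality. The case $p=1$ follows from
\cite[Theorem 2.14.1]{vdVW96}, and the general case then follows from
\cite[Proposition 3.1]{GLZ00}.

\begin{lemma}\label{lem:maximal}
Let $w$ be measurable with $|w|\le\gamma$ on an interval $J$. For $p\ge1$,
\[
\Big\|\sup_{I\subset J}\Big|\int_Iw\,d(\Hn-H_0)\Big|\Big\|_p
\le C_p\,\gamma\Big(\sqrt{H_0(J)/n}+1/n\Big),
\]
where the supremum is over intervals. For $p=1$ the term $1/n$ can be
omitted.
\end{lemma}

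We combine it with integration by parts: for a finite signed measure $\mu$
on $J$,
\begin{align}\label{parts}
\Big|\int_J\psi\,d\mu\Big|\le
\Big(\sup_J|\psi|+\TV_J(\psi)\Big)\sup_{I\subset J}|\mu(I)|.
\end{align}

For $v$ vanishing on $(-\infty,0)$, define
\[
Av\equiv v*dg=\sum_{i=0}^mb_iv(\cdot-a_i)+g'*v.
\]
If $v$ has bounded variation, then $Av=\int g_y\,dv(y)$. In particular
$AF=h_F$. We can write $Av=g(0)(v-\nu*v)$ with a probability measure $\nu$
on $(0,\infty)$. The renewal measure $\sum_{k\ge0}\nu^{*k}$ is finite on
bounded sets, so
\begin{align}\label{inverse}
\|v\|_{L_2[0,T]}\le C_T\|Av\|_{L_2[0,T]}\quad
\text{for all }T<\infty\text{ and }v\in L_2[0,T].
\end{align}

Differentiating the likelihood in the direction of a point mass gives the
inequality in
\begin{align}\label{fenchel}
\Phi_n(y)\equiv\int\frac{g_y}{\hat h_n}\,d\Hn\le1\ \text{ for }y\ge0,
\qquad\Phi_n=1\quad\hat F_n\text{-a.e.}
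\end{align}
The equality follows because $\int\Phi_n\,d\hat F_n=1$.

The next three propositions assume (G) and (F), and are proved in Section
\ref{sec:technical}. Put
\[
s_n\equiv n^{1/3}\big(\hat h_n^{1/2}-h_0^{1/2}\big),\qquad
u_n\equiv n^{1/3}\Delta_n.
\]

\begin{proposition}\label{prop:rate}
$\|s_n\|_2=\OP(1)$, and $\|u_n\|_{L_2[0,T]}=\OP(1)$ for every $T<\infty$.
\end{proposition}

Let $\mathcal X\equiv(0,M)$ if $a<\infty$, and
$\mathcal X\equiv(0,\infty)$ if $a=\infty$. For $w\in\{g,g'\}$ define
\[
\Psi_w(y)\equiv\int\frac{w_y}{\hat h_n}\,d\Hn-\int w,
\]
so that $\Psi_g=\Phi_n-1$.

\begin{proposition}\label{prop:linear}
Let $K\subset\mathcal X$ be a compact interval and $J\equiv K+[0,a]$.
\begin{enumerate}
\item On each bounded subinterval of $J$, $1/h_0$ is bounded, and w.h.p.\
the supremum and total variation of $1/\hat h_n$ are bounded by a constant.
\item For $w\in\{g,g'\}$, the map $y\mapsto w_y/h_0^{1/2}$ is continuous
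from $K$ to $L_2$, and w.h.p., for all $y\in K$,
\[
\big|\Psi_w(y)+2n^{-1/3}\langle s_n,w_y/h_0^{1/2}\rangle\big|
\le\zeta_{n,w}(y)+n^{-1/3}\eta_n.
\]
Here $\eta_n=\oP(1)$, $\E\sup_{y\in K}\zeta_{n,g}(y)\lesssim n^{-1/2}$ and
$\sup_{y\in K}\E\,\zeta_{n,g'}(y)\lesssim n^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:weak}
$\langle u_n,w\rangle=\oP(1)$ for each $w\in L_2$ with bounded support,
and $\langle s_n,w\rangle=\oP(1)$ for each $w\in L_2$ that vanishes on
$\{h_0=0\}$.
\end{proposition}

By Proposition \ref{prop:rate}, these two convergences are uniform over
compact subsets of $L_2[0,T]$ and of $L_2(\{h_0>0\})$, respectively.

Our last tool is deterministic.

\begin{lemma}\label{lem:unique}
A continuous path $B$ has at most one $(Q,f)$-isotonic regression. If
$r=1$ and $B(x)=o(x^2)$, it is the right derivative of the GCM of
$V(x)\equiv fx^2/2+B(x)/Q$.
\end{lemma}

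\begin{proof}
Let $G$ and $\tilde G$ be two solutions, and put
$\mathcal E(\rho)\equiv\int_{-\rho}^\rho|\tilde G-G|^2=o(\rho^3)$. Let
$\phi$ clip the $j$-th coordinate to $[-f_j\rho,f_j\rho]$, and put
$v\equiv\phi(\tilde G)-\phi(G)$. Both $G+v$ and $\tilde G-v$ have
non-decreasing coordinates, and $|v|\le|\tilde G-G|$. Fix
$\epsilon\in(0,1)$. For large $\rho$ we have $v=\tilde G-G$ on
$|x|\le(1-\epsilon)\rho$ and $v=0$ on $|x|\ge(1+\epsilon)\rho$.

Adding \eqref{VI} for $(G,v)$ and for $(\tilde G,-v)$ gives
$\int v^\top Q(\tilde G-G)\le0$. If $\kappa$ is the ratio of the smallest
to the largest eigenvalue of $Q$, it follows that
\[
\mathcal E\big((1+\epsilon)\rho\big)\ge
(1+\kappa)\,\mathcal E\big((1-\epsilon)\rho\big)
\quad\text{for all large }\rho.
\]
Choose $\epsilon$ with $(1+\epsilon)^3/(1-\epsilon)^3<1+\kappa$. Iteration
then contradicts $\mathcal E(\rho)=o(\rho^3)$ unless $\mathcal E\equiv0$.

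Now let $r=1$, let $\Gamma$ be the GCM of $V$, and let $G$ be its right
derivative. For every small $\epsilon>0$ we have
$(f-\epsilon)x^2/2-C_\epsilon\le\Gamma(x)\le V(x)$. Hence
$\Gamma(x)=fx^2/2+o(x^2)$, and $G(x)=fx+o(|x|)$ by convexity. The function
$V-\Gamma$ is non-negative and vanishes on the support of $dG$. So the
left side of \eqref{VI} equals
$-Q\int(V-\Gamma)\,dv=-Q\int(V-\Gamma)\,d(G+v)\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $z\in\mathcal Z$ and $0\le i\le m$, then $z-a_i$ lies in $\mathcal T$
or outside $[0,M]$. In particular $h_0=AF_0$ is continuous at $z$. Call
$x+[-R_0,R_0]$ the \emph{window} around $x$, and fix $R_0>0$ so small that:
\begin{itemize}
\item the windows around the points of $\mathcal Z\supset\mathcal T$ are
disjoint;
\item the windows around the $t_j$ lie in $(0,M)$, and
$0<c_0\le f_0\le C_0$ on them;
\item the window around any $z-a_i\notin[0,M]$ does not meet $[0,M]$.
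\end{itemize}
We apply Proposition \ref{prop:linear} with an interval $K$ containing the
windows around the $t_j$. For $|x|\le R_0$, put
$D_n(x)\equiv(\Delta_n(t_j+x))_{j\le r}$ and
\[
Q_n(x)\equiv\sum_{z\in\mathcal Z}
\frac{\beta_z\beta_z^\top}{\hat h_n(z+x)},\qquad
dW_n(x)\equiv\sum_{z\in\mathcal Z}
\frac{\beta_z\,d(\Hn-H_0)(z+x)}{\hat h_n(z+x)},
\]
with $W_n(0)=0$. Since $\hat h_n\le g(0)$, Proposition
\ref{prop:linear}(1) shows that w.h.p.\ the eigenvalues of all $Q_n(x)$
lie in a fixed compact subset of $(0,\infty)$.

A function $v:[-R_0,R_0]\to\R^r$ defines a function $\bar v$ on $\R$ by
$\bar v(t_j+x)\equiv v_j(x)$, with $\bar v=0$ elsewhere. We call $v$
\emph{admissible} if $\hat F_n+\bar v$ is a distribution function.

\subsubsection{Step 1: the local optimality condition}

\begin{lemma}\label{lem:basic}
There are $\epsilon_n=\oP(1)$ such that w.h.p., for all
$R\in[n^{-1/3},R_0]$ and all admissible $v$ supported in $[-R,R]$,
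\begin{align}\label{basic}
\int v^\top dW_n-\int v^\top Q_nD_n\,dx\le
\epsilon_nn^{-1/3}R\,\|v\|_\infty.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{fenchel},
$\int(\Phi_n-1)\,d\bar v=\int(\Phi_n-1)\,d(\hat F_n+\bar v)\le0$. By
Fubini's theorem the left side equals
$\int(A\bar v/\hat h_n)\,d\Hn-\int A\bar v$. The jump part of $A\bar v$
equals $\beta_z^\top v(x)$ at $z+x$, and vanishes outside the windows
around $\mathcal Z$. Therefore
\begin{align}\label{basic1}
\int v^\top dW_n-\sum_{z\in\mathcal Z}\int\beta_z^\top v(x)\,
\frac{(\hat h_n-h_0)(z+x)}{\hat h_n(z+x)}\,dx
+\int\bar v\,\Psi_{g'}\le0.
\end{align}

We first examine
$\hat h_n-h_0=\sum_ib_i\Delta_n(\cdot-a_i)+g'*\Delta_n$. The functions
$g'(z-\cdot)$, $0\le z\le T$, form a compact subset of $L_2[0,T]$. So
$g'*\Delta_n=\oP(n^{-1/3})$ uniformly on bounded sets, by Proposition
\ref{prop:weak}. On $[M,\infty)$ the function $\Delta_n$ is non-positive
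and non-decreasing, so for each $\delta>0$,
\begin{align}\label{outside}
\sup_{y\ge M+\delta}|\Delta_n(y)|\le
\delta^{-1}\Big|\int_M^{M+\delta}\Delta_n\Big|=\oP(n^{-1/3}).
\end{align}
Also $\Delta_n=0$ on $(-\infty,0)$. Hence, uniformly in $|x|\le R_0$,
\begin{align}\label{hlocal}
(\hat h_n-h_0)(z+x)=\beta_z^\top D_n(x)+\oP(n^{-1/3}).
\end{align}

Next, Propositions \ref{prop:linear} and \ref{prop:weak} give
$|\Psi_{g'}(y)|\le\zeta_{n,g'}(y)+\oP(n^{-1/3})$ uniformly on $K$. Summing
expectations over dyadic values of $R$ gives
\[
\sup_{n^{-1/3}\le R\le R_0}\frac1R\sum_{j=1}^r
\int_{t_j-R}^{t_j+R}\zeta_{n,g'}(y)\,dy=\OP(n^{-1/2}\log n).
\]
Inserting these estimates and \eqref{hlocal} into \eqref{basic1} proves
the lemma.
\end{proof}

\subsubsection{Step 2: iterating the localized envelope}
Let $N_n(R)$ be the supremum of $|(\Hn-H_0)(I)|$ over all intervals
$I\subset z+[-R,R]$ and all $z\in\mathcal Z$. Put
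\[
\Xi_n\equiv1+\sup_{n^{-1/3}\le R\le R_0}n^{1/3}N_n(R)/R.
\]
Lemma \ref{lem:maximal} gives $\|N_n(R)\|_p\le C_p\sqrt{R/n}$ in this
range. Summing over dyadic $R$, we get $\sup_n\|\Xi_n\|_p<\infty$ for
every $p$.

\begin{proposition}\label{prop:envelope}
W.h.p., for all $|x|\le R_0/2$,
\[
|D_n(x)|\le C\,\Xi_n\,n^{-1/3}\big(1+n^{1/3}|x|\big)^{2/3}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal E(R)\equiv\int_{-R}^R|D_n|^2$ and
$e(R)\equiv\mathcal E(R)/R^3$. Let $n^{-1/3}\le R\le R_0$.

\emph{From an $L_2$ bound to an envelope.} Suppose that
$\Delta_n(t_j+x)=s>0$ with $|x|\le R/2$. As $\hat F_n$ is non-decreasing,
$\Delta_n\ge s/2$ on an interval of length $\min\{R/2,s/(2C_0)\}$ to the
right of $t_j+x$. A negative value propagates to the left in the same way.
Hence, if $e(R)\le1$,
\begin{align}\label{envelope}
\sup_{|x|\le R/2}|D_n(x)|\le C_1e(R)^{1/3}R.
\end{align}
Put $\tau\equiv c_0^{-1}C_1e(R)^{1/3}R$. Fix a constant $e_0\in(0,1]$ so
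small that $e(R)\le e_0$ implies $\tau\le R/8$.

\emph{From the envelope to a new $L_2$ bound.} Assume $e(R)\le e_0$, and
let $\rho\in[R/4,3R/8]$. Let $\phi_j$ be the clip to
$[F_0(t_j-\rho),F_0(t_j+\rho)]$, and put
\[
\bar v\equiv\sum_{j=1}^r\big\{\phi_j(F_0)-\phi_j(\hat F_n)\big\}.
\]
The clipping intervals are disjoint, so $y\mapsto y-\sum_j\phi_j(y)$ is
non-decreasing. Hence $\hat F_n+\bar v$ is non-decreasing. By
\eqref{envelope} and the choice of $\tau$,
\[
\hat F_n(t_j+\rho+\tau)\ge F_0(t_j+\rho),\qquad
\hat F_n(t_j-\rho-\tau)\le F_0(t_j-\rho).
\]
So the $j$-th summand vanishes at distance $\rho+\tau$ or more from $t_j$,
and $\bar v$ comes from an admissible $v$. Again by \eqref{envelope},
$v=-D_n$ on $|x|\le\rho-\tau$. Moreover $|v|\le|D_n|$ everywhere, and
$\|v\|_\infty+\TV(v)\lesssim R$.

By \eqref{parts} and Proposition \ref{prop:linear}(1),
$|\int v^\top dW_n|\lesssim RN_n(R)\le\Xi_nn^{-1/3}R^2$. Lemma
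\ref{lem:basic} and the eigenvalue bounds for $Q_n$ now give
\[
\mathcal E(R/8)\le\mathcal E(\rho-\tau)\lesssim
\mathcal E(\rho+\tau)-\mathcal E(\rho-\tau)+\Xi_nn^{-1/3}R^2.
\]
The average of $\mathcal E(\rho+\tau)-\mathcal E(\rho-\tau)$ over $\rho$
is at most $16(\tau/R)\mathcal E(R)$. Thus, for a constant $C_2\ge1$,
\begin{align}\label{iterate}
e(R)\le e_0\quad\Longrightarrow\quad
e(R/8)\le C_2\big(e(R)^{4/3}+\Xi_nn^{-1/3}/R\big).
\end{align}

\emph{Iteration.} Decrease $e_0$ so that $C_2e_0^{1/3}\le1$, and put
$R_*\equiv C_2\Xi_nn^{-1/3}/e_0$. If $R\ge R_*$ and $e(R)\le e_0R_*/R$,
then \eqref{iterate} gives $e(R/8)\le2e_0R_*/R\le e_0R_*/(R/8)$. By
Proposition \ref{prop:rate}, $e(R_0)=\OP(n^{-2/3})$. So w.h.p.\
$R_0\ge R_*$ and $e(R_0)\le e_0R_*/R_0$. By induction, $e(R)\le e_0R_*/R$
for all $R=8^{-l}R_0\ge R_*$. Applying \eqref{envelope} with the smallest
such $R$ that is at least $2|x|$, we obtain
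$|D_n(x)|\lesssim R_*^{1/3}(R_*+|x|)^{2/3}$. This implies the claim.
\end{proof}

\subsubsection{Step 3: passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $B_n(x)\equiv n^{2/3}W_n(n^{-1/3}x)$, and fix $L\ge1$. By
\eqref{hlocal} and Proposition \ref{prop:envelope}, $\hat h_n-h_0(z)$ is
uniformly $\oP(1)$ on $z+[-Ln^{-1/3},Ln^{-1/3}]$. Its total variation
there is also $\oP(1)$. Indeed, $g'*\hat F_n$ is Lipschitz with constant
$\|g'\|_\infty$, and the $\hat F_n$-mass of the corresponding interval
around $z-a_i$ is $\oP(1)$ by Proposition \ref{prop:envelope} and
\eqref{outside}.

By \eqref{parts}, we may therefore replace $\hat h_n(z+\cdot)$ by $h_0(z)$
in $B_n$ and in $Q_n(n^{-1/3}\cdot)$, with an error that is uniformly
$\oP(1)$ on $[-L,L]$. The local empirical processes at the distinct points
$z\in\mathcal Z$ converge jointly to independent two-sided Brownian
motions with variances $h_0(z)$. By \eqref{defQ},
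$B_n\rightsquigarrow B$ locally uniformly.

By Proposition \ref{prop:envelope} and Helly's theorem, $G_n$ is tight in
$L_{1,\mathrm{loc}}$. Let $(G,B)$ be a limit in distribution of
$(G_n,B_n)$ along a subsequence. By the same proposition and Fatou's
lemma,
\begin{align}\label{growth}
\Big\|\sup_x\frac{|G(x)-xf|}{(1+|x|)^{2/3}}\Big\|_p<\infty
\quad\text{for every }p.
\end{align}
Rescaling \eqref{basic} shows that, for each $L$,
\begin{align}\label{basic2}
\sup_v\int v^\top\big\{dB_n-Q(G_n(x)-xf)\,dx\big\}\le\oP(1),
\end{align}
where the supremum is over all $v$ supported in $[-L,L]$ with
$\TV(v)\le L$ such that $G_n+v$ has non-decreasing coordinates. By
Skorokhod's representation and passage to a further subsequence, we may
assume that $(G_n,B_n)\to(G,B)$ and that \eqref{basic2} holds with $o(1)$,
almost surely and for all integers $L$.

Fix such an outcome, and let $v$ be as in Definition \ref{def:iso}. Choose
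a coordinatewise clip $\phi$ so wide that $v=\phi(G+v)-\phi(G)$, and put
$v_n\equiv\phi(G+v)-\phi(G_n)$. Then $G_n+v_n$ has non-decreasing
coordinates. The $v_n$ have uniformly bounded variation, are supported in
a fixed compact set for large $n$, and converge to $v$ in $L_1$. Hence
$dv_n\to dv$ weakly, and \eqref{basic2} for $v_n$ gives \eqref{VI} for
$v$. In view of \eqref{growth}, $G$ is a $(Q,f)$-isotonic regression of
$B$.

By Lemma \ref{lem:unique}, $G$ is determined by $B$. So all subsequential
limits have the same law, and the whole sequence converges. For fixed $y$,
$G(\cdot+y)-yf$ is the isotonic regression of $B(\cdot+y)-B(y)$, which
proves stationarity. A monotone process has at most countably many fixed
discontinuities, so by stationarity $G$ has none. For monotone processes,
convergence in $L_{1,\mathrm{loc}}$ to such a limit implies convergence of
the finite-dimensional distributions.
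\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chernoff}]
By Lemma \ref{lem:unique}, $G(0)$ is the slope at zero of the GCM of
$f_0(t)x^2/2+I(t)^{-1/2}W(x)$. It is classical (see \cite{GJ14}) that the
GCM of $fx^2/2+\sigma W(x)$ is almost surely differentiable at zero, with
slope distributed as $(4\sigma^2f)^{1/3}\Ch$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:regimes}}

We need a continuity property of the GCM. Let $V(x)=x^2/2+\sigma W(x)$,
and let $V_k$ be continuous with
\begin{align}\label{close}
\sup_x|V_k(x)-V(x)|/(1+x^2)\to0.
\end{align}
Then the slope at zero of the GCM of $V_k$ converges to that of $V$.
Indeed, the former minimizes the convex function
$s\mapsto\sup_x\{sx-V_k(x)\}$. These functions converge pointwise to the
corresponding function for $V$, which almost surely has a unique
minimizer.

\begin{proof}[Proof of Theorem \ref{thm:regimes}]
The two coordinates play symmetric roles. So it suffices to let
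$\theta\equiv f_2/f_1\to0$ and to find the limits of both $G_1(0)$ and
$G_2(0)$. By Brownian scaling, replacing $f$ by $\lambda f$ replaces $G$
in law by $\lambda^{1/3}G(\lambda^{2/3}\cdot)$. We may thus take
$f=(1,\theta)^\top$ with $\theta\le1$. Constants below are uniform along
the sequence of models.

Put $D(x)\equiv G(x)-xf$ and $j'\equiv3-j$. Apply \eqref{VI} to
perturbations of the $j$-th coordinate only. By Lemma \ref{lem:unique},
$G_j$ is the right derivative of the GCM $\Gamma_j$ of
\begin{align}\label{Vj}
V_j(x)\equiv\frac{f_jx^2}2+\frac{B_j(x)}{Q_{jj}}
-\frac{Q_{12}}{Q_{jj}}\int_0^xD_{j'}(y)\,dy.
\end{align}
The function $\Lambda_j\equiv Q_{jj}(V_j-\Gamma_j)$ is non-negative and
vanishes on the support of $dG_j$. In vector form,
\begin{align}\label{Lambda}
d\Lambda=dB-QD\,dx.
\end{align}

\emph{Uniform moments of $D$.} Considering the contact points of $V_j$ and
$\Gamma_j$ nearest to zero, we have
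\[
\inf_{y\ge0}\frac{V_j(y)-V_j(-1)}{y+1}\le G_j(0)\le
\sup_{y\le0}\frac{V_j(1)-V_j(y)}{1-y}.
\]
In the upper bound the parabola contributes at most $1/2$, and in the
lower bound at least $-1/2$. The Brownian term contributes a variable with
moments of all orders. For a stationary process $\xi$ and $p>1$, Wiener's
dominated ergodic theorem \cite{Kr85} states that
$\|\sup_{T>0}T^{-1}\int_0^T|\xi|\,\|_p\le\frac p{p-1}\|\xi(0)\|_p$.
Applying it in both time directions gives
\[
\|D_j(0)\|_p\le C_p+2^{1/p}\frac p{p-1}\,
\frac{|Q_{12}|}{Q_{jj}}\,\|D_{j'}(0)\|_p,\qquad j=1,2.
\]
Both sides are finite by Theorem \ref{thm:main}, and
$Q_{12}^2/(Q_{11}Q_{22})$ is bounded away from one. For large $p$,
substituting one inequality into the other gives $\|D(0)\|_p\le C_p$. This
bound then holds for all $p$.

\emph{Growth of $\Lambda_1$.} Let $L$ be the least positive integer with
$G_1(-L)<G_1(0)$. If $L>l$, then $D_1(-l)-D_1(0)=l$. So $L$ has uniformly
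bounded moments of all orders. Since $\Lambda_1$ vanishes somewhere in
$[-L,0]$, \eqref{Lambda} gives
\[
\sup_{[0,1]}\Lambda_1\le2\sup_{[-L,1]}|B_1|+C\int_{-L}^1|D|.
\]
The right side has uniformly bounded moments, by summing over the values
of $L$ and using the Cauchy--Schwarz inequality. The same bound holds on
every unit interval. Summing eighth moments, we get
\begin{align}\label{Lambdagrowth}
\big\|\sup_x\Lambda_1(x)/(1+|x|)^{1/4}\big\|_8\le C.
\end{align}

\emph{The second coordinate.} Multiplying \eqref{Lambda} by $Q^{-1}$ and
integrating, we find that
\[
\frac{\theta x^2}2+(Q^{-1}B)_2(x)-(Q^{-1})_{21}\Lambda_1(x)
=\Gamma_2(x)+(Q^{-1})_{22}\Lambda_2(x)+\text{const}.
\]
Since $\Lambda_2\ge0$ vanishes on the support of $dG_2$, the GCM of the
right side is $\Gamma_2+\text{const}$. Substitute $x=\theta^{-2/3}y$ and
multiply by $\theta^{1/3}$. Then $\theta^{-1/3}G_2(0)$ is the slope at
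zero of the GCM of
\[
\frac{y^2}2+\theta^{1/3}(Q^{-1}B)_2(\theta^{-2/3}y)
-(Q^{-1})_{21}\,\theta^{1/3}\Lambda_1(\theta^{-2/3}y).
\]
The second term is a Brownian motion with variance $(Q^{-1})_{22}$. By
\eqref{Lambdagrowth}, the third is $\OP(\theta^{1/6})(1+|y|)^{1/4}$
uniformly in $y$. Thus \eqref{close} holds in probability, and
\[
\big(4\theta(Q^{-1})_{22}\big)^{-1/3}G_2(0)\rightsquigarrow\Ch.
\]
After exchanging the labels, this is claim (2).

\emph{The first coordinate.} The last display and the moment bound give
$\E|D_2(0)|\to0$. By stationarity,
\[
\E\sup_x\frac{|\int_0^xD_2|}{1+x^2}\le
\E\int\frac{|D_2(y)|}{1+y^2}\,dy\to0.
\]
So \eqref{close} holds in probability for $V_1$ in \eqref{Vj}, whose
Brownian part has variance $1/Q_{11}$. This is claim (1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:dichotomy}}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
The case $m=0$ is Corollary \ref{cor:chernoff}. Let $m\ge1$ and
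$d\equiv\min_i(a_i-a_{i-1})$. Choose $M\in(d,2d)$ so that no difference
$a_i-a_j$ lies in $(d,M]$, and put $t\equiv(M-d)/2$. For any smooth
positive density $f_0$ on $[0,M]$, the cluster is $\{t,t+d\}$ and
\[
Q_{12}=\sum_{i:\,a_i-a_{i-1}=d}\frac{b_ib_{i-1}}{h_0(t+a_i)}.
\]
We can arrange that $Q_{12}\ne0$. If $a_1>d$, all terms are positive,
because $b_i<0$ for $i\ge1$. If $a_1=d$, take $F_0(t+d)$ small. Then the
term $i=1$ dominates, since $h_0(t+a_1)\le g(0)F_0(t+d)$, whereas
$h_0(t+a_i)\ge g(a_i-d)(1-F_0(t+d))$ for $i\ge2$.

Now take smooth positive densities $f^{(k)}\to f_0$ in $L_1[0,M]$ with
$f^{(k)}(t)\to0$ and $f^{(k)}(t+d)\to f_0(t+d)$. Their matrices converge
to $Q$. By Theorem \ref{thm:regimes}(2), the true limit $G_1(0)$ for
$f^{(k)}$, divided by the conjectured scale in \eqref{conj}, converges in
law as $k\to\infty$ to
\[
\big(1-Q_{12}^2/(Q_{11}Q_{22})\big)^{-1/3}\,\Ch.
\]
This law differs from that of $\Ch$, so \eqref{conj} fails for all large
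$k$.
\end{proof}

\section{Proofs of technical results}\label{sec:technical}

Put $\ell\equiv\min\{1,a/2\}$. For any distribution function $F$ and any
$\alpha\le z<z'\le\alpha+\ell$, monotonicity of $g$ gives
\begin{align}\label{onesided}
h_F(z')-h_F(z)\le g(0)F(z,z'],\qquad h_F(z)\ge g(\ell)F(\alpha,z],
\end{align}
where $F(z,z']\equiv F(z')-F(z)$. The second inequality also holds at $z'$.

\subsection{Proof of Proposition \ref{prop:rate}}

\begin{proof}
By \eqref{fenchel}, and since $g_y(z)=0$ for $y>z$,
\[
\int y^4\,d\hat F_n(y)=\int y^4\Phi_n(y)\,d\hat F_n(y)
\le\int z^4\,d\Hn(z).
\]
So w.h.p.\ $\hat F_n$ belongs to the class
$\mathcal F\equiv\{F:\int y^4\,dF\le\E Z_1^4+1\}$, which contains $F_0$.

For $F\in\mathcal F$ we have
$h_F(z)\le g(z/2)+g(0)(1-F(z/2))\lesssim(1+z)^{-4}$. By \eqref{onesided},
\[
\sqrt{h_F(z')}-\sqrt{h_F(z)}\le\frac{2g(0)}{\sqrt{g(\ell)}}
\Big(\sqrt{F(\alpha,z']}-\sqrt{F(\alpha,z]}\Big).
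\]
Hence on $[(l-1)\ell,l\ell]$ the supremum and the positive variation of
$h_F^{1/2}$ are at most $Cl^{-2}$, and so is its total variation. By the
bracketing bound for monotone functions \cite[Theorem 2.7.5]{vdVW96},
these restrictions are covered by $\exp(Cl^{-2}/\epsilon_l)$ brackets of
$L_2$ size $\epsilon_l$. Taking $\epsilon_l=\epsilon l^{-3/4}$, we see
that $\{h_F:F\in\mathcal F\}$ has Hellinger bracketing entropy at most
$C/\epsilon$.

The maximum likelihood estimator over a class of densities with this
entropy, containing the true density, converges at rate $n^{-1/3}$ in
Hellinger distance \cite[Theorem 7.4]{vdG00}. Thus $\|s_n\|_2=\OP(1)$.
Since $|Au_n|\le2g(0)^{1/2}|s_n|$, the bound on $u_n$ follows from
\eqref{inverse}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}

\begin{proof}
Write $K=[\alpha,\beta]$, and cut $J$ into consecutive intervals $I_l$ of
length $\ell$ (the last may be shorter if $a<\infty$). Much as in
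\cite{HW18}, we bound the empirical process by an envelope on each
interval and add the bounds.

\emph{Envelopes.} By Proposition \ref{prop:rate}, $\hat F_n\to F_0$
weakly in probability. If $a<\infty$, take
$\delta\equiv\min\{a,M-\beta\}/2$. For $z\in J$, the length of
$[z-a+\delta,z]\cap[0,M]$ is bounded away from zero. So w.h.p.\ the masses
of this interval under $F_0$ and $\hat F_n$ are bounded below, uniformly
in $z\in J$. As $g(a-\delta)>0$, we get $\hat h_n\wedge h_0\ge c$ on $J$.
If $a=\infty$, then $h_F(z)\ge F(\alpha)g(z)$ on $J$, so w.h.p.\
$\hat h_n\wedge h_0\ge cg$ on $J$. Put $q_l\equiv c$ in the first case and
$q_l\equiv c\inf_{I_l}g$ in the second. Then w.h.p.\
$\hat h_n\wedge h_0\ge q_l$ on $I_l$ for all $l$.

Let $\gamma_l$ be the supremum of $g_y(z)+|g'_y(z)|$ over $y\in K$ and
$z\in I_l$. We claim that
\begin{align}\label{summable}
\sum_l\omega_l<\infty,\qquad
\omega_l\equiv\frac{\gamma_l}{q_l}\sup_{I_l}h_0^{1/2}.
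\end{align}
If $a<\infty$, the sum has finitely many terms. If $a=\infty$ and $I_l$
has a large left endpoint $z$, then with $L\equiv\beta+M+1$,
\[
\omega_l\lesssim\frac{g(z-L)^{3/2}}{g(z+1)}
\le\int_{z+1}^{z+2}\frac{g(y-L-2)^{3/2}}{g(y)}\,dy,
\]
and \eqref{tail} applies.

Let $z_l$ be the left endpoint of $I_l$, and put
$\chi(z)\equiv q_l+g(\ell)\hat F_n(z_l,z]$. By \eqref{onesided},
$\hat h_n\ge\chi/2$ on $I_l$, and for $z<z'$ in $I_l$,
\[
\frac1{\hat h_n(z)}-\frac1{\hat h_n(z')}\le
\frac{4g(0)}{g(\ell)}\Big(\frac1{\chi(z)}-\frac1{\chi(z')}\Big).
\]
So the supremum and the total variation of $1/\hat h_n$ on $I_l$ are at
most $C/q_l$. This proves (1).

\emph{The stochastic term.} We have
\begin{align}\label{split}
\Psi_w(y)=\int\frac{w_y}{\hat h_n}\,d(\Hn-H_0)
-n^{-1/3}\int s_nw_y\,\frac{\hat h_n^{1/2}+h_0^{1/2}}{\hat h_n}.
\end{align}
By \eqref{parts}, the first term is bounded in absolute value by
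\[
\zeta_{n,w}(y)\equiv\sum_l\frac C{q_l}\sup_{I\subset I_l}
\Big|\int_Iw_y\,d(\Hn-H_0)\Big|.
\]
Lemma \ref{lem:maximal} and \eqref{summable} give
$\E\,\zeta_{n,w}(y)\lesssim n^{-1/2}$. For $w=g$, the variation of $g_y$
on $I_l$ is at most $2\gamma_l$. A second use of \eqref{parts} removes the
dependence on $y$, and gives $\E\sup_y\zeta_{n,g}(y)\lesssim n^{-1/2}$.

\emph{The second term in \eqref{split}.} Let $\gamma$ and $\omega$ be the
step functions equal to $\gamma_l$ and $\omega_l$ on $I_l$. By
\eqref{summable}, $\omega\in L_2(J)$. W.h.p.,
\[
\gamma\,\Big|\frac{\hat h_n^{1/2}+h_0^{1/2}}{\hat h_n}
-\frac2{h_0^{1/2}}\Big|\le4\omega\quad\text{on }J.
\]
On each $I_l$ the left side tends to zero in $L_2$, in probability, by
Proposition \ref{prop:rate}. So its $L_2(J)$ norm is $\oP(1)$, and the
expansion in (2) follows from the Cauchy--Schwarz inequality. Finally,
$|w_y|/h_0^{1/2}\le\omega$. Together with the continuity of translation in
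$L_2$, this shows that $y\mapsto w_y/h_0^{1/2}$ is continuous.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weak}}

\begin{proof}
Put $\lambda_n(y)\equiv2\langle s_n,g_y/h_0^{1/2}\rangle$, a continuous
function on $\mathcal X$. By \eqref{fenchel} and Proposition
\ref{prop:linear}, for every compact $K\subset\mathcal X$,
\begin{align}\label{slack}
\sup\big\{|\lambda_n(y)|:y\in K\cap\supp\hat F_n\big\}=\oP(1).
\end{align}

\emph{Reduction to a deterministic sequence.} Suppose the proposition
fails for some $w$. Along a subsequence we can then pick one sample for
each $n$ such that $\|s_n\|_2$ stays bounded, the supremum in
\eqref{slack} tends to zero for every $K$, and the inner product with $w$
stays away from zero. Passing to a further subsequence, $s_n\to s$ weakly
in $L_2$ and, by \eqref{inverse}, $u_n\to u$ weakly in each $L_2[0,T]$.
Since $Au_n-2h_0^{1/2}s_n=n^{-1/3}s_n^2\to0$ in $L_1$,
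\[
Au=2h_0^{1/2}s.
\]
We will show that $Au=0$. Then $s=0$ on $\{h_0>0\}$ and, by
\eqref{inverse}, $u=0$, which is a contradiction.

Define $\langle v,v'\rangle_*\equiv\int_{\{h_0>0\}}vv'/h_0$, with norm
$\|\cdot\|_*$. Then $\|Au\|_*<\infty$. By Proposition
\ref{prop:linear}(2), $\lambda_n$ converges locally uniformly on
$\mathcal X$ to the continuous function
$\lambda(y)\equiv\langle Au,g_y\rangle_*$. By \eqref{slack}, $\lambda$
vanishes at every point of $\mathcal X$ that is a limit of support points
of the $\hat F_n$. In particular $\lambda=0$ on $(0,M)$.

For $\delta>0$, $\beta\in\mathcal X$ and $v\in L_2$ supported in
$[0,\beta]$, we have
\begin{align}\label{bounded}
\|\one_{[\delta,\infty)}Av\|_*\le C_{\delta,\beta}\|v\|_2.
\end{align}
Indeed, $Av$ is supported in $[0,\beta+a]$, and $h_0$ is bounded below on
bounded subsets of $[\delta,\beta+a]$. If $a=\infty$, then for large $z$
we have $|Av(z)|\lesssim\|v\|_2\,g(z-\beta-1)$ and $h_0(z)\gtrsim g(z)$,
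so \eqref{tail} controls the tail.

For $v\in C_c^\infty(0,M)$ we have
$\langle Au,Av\rangle_*=\int\lambda v'=0$. By \eqref{bounded} and density,
\begin{align}\label{orth}
\langle Au,Av\rangle_*=0\quad
\text{for all }v\in L_2\text{ with compact support in }(0,M).
\end{align}
Write $u=u^-+u^+$ with $u^-\equiv u\one_{[0,M/2]}$. It remains to extend
\eqref{orth} to $v=u^-$ and $v=u^+$.

\emph{The left end.} Put $\delta\equiv\min\{a,M\}/2$ and
$v^\epsilon\equiv u^-(\cdot-\epsilon)$ for $0<\epsilon<M/4$. On
$[0,\delta]$ we have $Av^\epsilon=(Au)(\cdot-\epsilon)$ and
$g(\delta)F_0\le h_0\le g(0)F_0$. As $F_0$ is non-decreasing,
$\|\one_{[0,\delta]}Av^\epsilon\|_*\lesssim\|Au\|_*$. Together with
\eqref{bounded}, this shows that $\|Av^\epsilon\|_*$ is bounded. Since
$Av^\epsilon\to Au^-$ in $L_2$ as $\epsilon\to0$, the convergence also
holds weakly for $\langle\cdot,\cdot\rangle_*$. So \eqref{orth} gives
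$\langle Au,Au^-\rangle_*=0$.

\emph{The right end when $a<\infty$.} For $0<\delta<a$,
\[
\big(1-\hat F_n(M+\delta)\big)\,\Prob(Y_1>a-\delta)
\le\int_{M+a}^\infty\hat h_n\le n^{-2/3}\|s_n\|_2^2.
\]
Hence $u=0$ on $(M,\infty)$, and \eqref{orth} applies to
$v^\epsilon\equiv u^+(\cdot+\epsilon)$ for $0<\epsilon<M/4$. Put
$z_0\equiv\max\{M,M/2+a\}<M+a$. The function $Av^\epsilon$ vanishes to the
left of $M/4$, and $h_0$ is bounded below on $[M/4,z_0]$. To the right of
$z_0$ we have $Av^\epsilon=(Au)(\cdot+\epsilon)$, and $h_0$ is
non-increasing. So $\|Av^\epsilon\|_*$ is bounded, and
$\langle Au,Au^+\rangle_*=0$ as before.

\emph{The right end when $a=\infty$.} By \eqref{bounded} and
\eqref{orth}, $A(u\one_{(M/2,M)})$ has finite norm and is orthogonal to
$Au$. So $\tilde u\equiv u\one_{[M,\infty)}$ satisfies
$\|A\tilde u\|_*<\infty$, and we must show that
$\langle Au,A\tilde u\rangle_*=0$.

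On $(M,\infty)$ each $u_n$ is non-positive and non-decreasing, and hence
so is a version of $u$. Let $\mu\equiv du$ on this interval. Every point
of $(M,\infty)$ in the support of $\mu$ is a limit of support points of
the $\hat F_n$. Therefore $\lambda=0$ $\mu$-almost everywhere. Also
$\lambda(M)=0$ by continuity.

Put $v^\epsilon(y)\equiv u(y\vee(M+\epsilon))\one_{[M,\infty)}(y)$. The
difference $\tilde u-v^\epsilon$ is supported in $[M,M+\epsilon]$ and is
bounded by $|u|$. So $\|Av^\epsilon-A\tilde u\|_*\to0$ by \eqref{bounded}.
Moreover,
\[
Av^\epsilon=u(M+\epsilon)\,g_M+\int_{(M+\epsilon,\infty)}g_y\,d\mu(y).
\]
The last integral has a non-negative integrand, and it has finite norm
because the other two terms do. Fubini's theorem therefore applies and
gives
\[
\langle Au,Av^\epsilon\rangle_*=u(M+\epsilon)\lambda(M)
+\int_{(M+\epsilon,\infty)}\lambda\,d\mu=0.
\]
Letting $\epsilon\to0$ gives $\langle Au,A\tilde u\rangle_*=0$.

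In both cases $\|Au\|_*=0$. Since $Au=2h_0^{1/2}s$ also vanishes on
$\{h_0=0\}$, we conclude that $Au=0$.
\end{proof}

\end{document}
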